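\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{criterion}[thm]{Criterion}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\fn}{\mathfrak n}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bL}{\mathbf L}
\newcommand{\bR}{\mathbf R}\newcommand{\bU}{\mathbf U}
\DeclareMathOperator{\PD}{PD}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ch}{Ch}
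\DeclareMathOperator{\Rad}{Rad}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}\DeclareMathOperator{\dist}{dist}

\title{Charmenability and Stiffness of $S$-Arithmetic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which $S$-arithmetic groups over a global field are charmenable, for any set of places $S$ and in the presence of a radical (whose unipotent part is assumed split in positive characteristic). The proof rests on stiffness of the action on the characters of the amenable radical. Over number fields we prove stiffness for every generating random walk, with no moment condition. In particular, for any random walk generating $\SL_d(\Z)$, every stationary measure on the torus is invariant, as Furstenberg suggested. Over function fields we prove stiffness under a finite first moment, and we show that it can fail for heavy tailed walks.
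\end{abstract}

\section{Introduction}

A countable group $\Lambda$ acts by conjugation on the compact convex set $\PD_1(\Lambda)$ of its normalized positive-definite functions. As in \cite{BV}, the fixed points are called \emph{traces} and the extreme traces are called \emph{characters}. They form the spaces $\Tr(\Lambda)$ and $\Ch(\Lambda)$. We write $\Rad(\Lambda)$ for the amenable radical.

\begin{defn}[\cite{BBHP}]
The group $\Lambda$ is \emph{charmenable} if
\begin{enumerate}
\item each non-empty invariant compact convex subset of $\PD_1(\Lambda)$ contains a trace, and
\item each character vanishes off $\Rad(\Lambda)$ or has an amenable GNS von Neumann algebra.
\end{enumerate}
\end{defn}

Bader and Vigdorovich \cite{BV} determined which arithmetic subgroups of connected $\Q$-algebraic groups are charmenable, by means of a stiffness theorem for a special class of random walks. They left open the case of $S$-arithmetic groups and the case of general random walks. We treat both.

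Throughout, $K$ is a global field, $S$ is a non-empty set of places containing the archimedean ones, and $\cO_S$ is the ring of $S$-integers. We consider a connected linear algebraic $K$-group $\bG\le\GL_n$ with solvable radical $\bR$ and unipotent radical $\bU$, and we assume that \emph{$\bU$ is defined and split over $K$}. This is automatic for number fields. For function fields it is a restriction, and we do not treat the groups which violate it, such as non-reductive pseudo-reductive groups.

\begin{defn}
A subgroup of $\bG(K)$ is \emph{$S$-arithmetic} if it is commensurable with $\bG(K)\cap\GL_n(\cO_S)$. The \emph{$S$-rank} of a semisimple $K$-group is the sum of its $K_v$-ranks over $v\in S$. The group is \emph{$S$-isotropic} if this sum is positive.
\end{defn}

\begin{Thm}\label{A}
Let $S$ be finite or infinite. An $S$-arithmetic subgroup of $\bG$ is charmenable if and only if the $S$-rank of $\bG/\bR$ differs from $1$ and $\bG/\bR$ has at most one $S$-isotropic almost $K$-simple factor.
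\end{Thm}

The main theorem of \cite{BV} is the case $K=\Q$, $S=\{\infty\}$. Theorem~\ref{A} applies, for instance, to
\[
\SL_2(\Z[1/p])\ltimes\Z[1/p]^2,\qquad \SL_3(\F_p[t])\ltimes\F_p[t]^3,\qquad \GL_n(K)\ltimes K^n .
\]
These groups therefore satisfy the dichotomies for normal subgroups, traces, stabilizers, unitary representations and operator algebras which are derived from charmenability in \cite[\S3]{BBHP} and \cite[\S6]{BV}.

We turn to stiffness. A probability measure $\mu$ on a countable group $\Gamma$ is \emph{generating} if its support generates $\Gamma$ as a group.

\begin{defn}
An action of $\Gamma$ on a Polish space is \emph{$\mu$-stiff} if every Borel probability measure $\nu$ with $\sum_\gamma\mu(\gamma)\gamma\nu=\nu$ is $\Gamma$-invariant.
\end{defn}

For finite $S$, a measure on $\bG(K)$ has a \emph{finite first moment} if it integrates $\sum_{v\in S}\log\|\Ad(\cdot)\|_v$, where $\Ad$ is the adjoint action on the Lie algebra of $\bG/\bR$.

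\begin{Thm}\label{B}
Let $S$ be finite, let $\Lambda$ be an $S$-arithmetic subgroup of $\bG$ and let $\mu$ be a generating measure on $\Lambda$. If $K$ is a function field, assume that $\mu$ has a finite first moment. Then the action of $\Lambda$ on $\Ch(\Rad(\Lambda))$ is $\mu$-stiff.
\end{Thm}

In \cite{BV} this is proved for $K=\Q$, $S=\{\infty\}$ and Furstenberg measures, namely those whose Poisson boundary is the flag manifold with its Lebesgue class. The core of the number field case is the following statement, in which the acting group need not be arithmetic.

\begin{Thm}\label{C}
Let $\Gamma\le\GL_d(\Q)$ be a group whose Zariski closure has a semisimple identity component, and let $A\le\Q^d$ be a $\Gamma$-invariant subgroup. Then the action of $\Gamma$ on the Pontryagin dual $\hat A$ is $\mu$-stiff for every generating measure $\mu$.
\end{Thm}

Furstenberg \cite{Fur} proved that the action of $\SL_d(\Z)$ on the torus is stiff for certain measures, and suggested that this holds for all generating measures (see the introduction of \cite{BFLM}). Theorem~\ref{C} confirms this. Over function fields, by contrast, the moment assumption in Theorem~\ref{B} cannot be omitted, even in higher rank.

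\begin{Prop}\label{D}
Let $n\ge3$ be divisible by the prime $p$ and let $\Lambda=\SL_n(\F_p[t])\ltimes\mathfrak{sl}_n(\F_p[t])$. There is a measure $\mu$, whose support generates $\Lambda$ as a semigroup, for which the action on $\Ch(\Rad(\Lambda))$ is not $\mu$-stiff.
\end{Prop}

\subsection{Related works}

For almost simple $\bG$, charmenability in higher rank is due to Boutonnet--Houdayer \cite{BH}, Bader--Boutonnet--Houdayer--Peterson \cite{BBHP} and Bader--Boutonnet--Houdayer \cite{BBH}. We use their results, and we pass from stiffness to charmenability as in \cite{BBHP,BV}. Bekka and Francini \cite{BF} classified the characters of groups of rational points over number fields which are generated by unipotents.

Stiffness on tori is known under moment assumptions. Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} and He--de Saxc\'e \cite{HdS} assume an exponential moment, Benoist--Quint \cite{BQ} assume compact support, and Eskin--Lindenstrauss \cite{EL} and B\'enard--de Saxc\'e \cite{BdS} assume a first moment. We know of no earlier result for arbitrary measures on $\SL_d(\Z)$. We do not reprove the theorem of Benoist and Quint. We reduce to it, by moving from the given solenoid to the dual of the algebra spanned by $\Gamma$, where the random walk can be exchanged for a finitely supported one.

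The proof in \cite{BV} relies, through a theorem of Mozes, on unipotent dynamics. In positive characteristic that theory is only partially available (see \cite{MSG}), and we instead show directly that a Furstenberg entropy vanishes. The argument combines supermodularity of entropy with a maximal destabilizing subspace in the style of Harder and Narasimhan. Submodularity plays a related role in the projection estimates of B\'enard and He \cite{BeH}.

Our passage from nilpotent to abelian groups is a form of the orbit method \cite{Howe}, and uses the convolution argument of Boyarchenko and Sabitova \cite{BS}. The random walk in Proposition~\ref{D} is built with the method of records of Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}.

\subsection{The structure of this paper}

We collect facts on random walks in \S\ref{s:stat} and on traces in \S\ref{s:char}. Theorems~\ref{B} and~\ref{C} and Proposition~\ref{D} are proved in \S\ref{s:stiff}. Theorem~\ref{A} is proved in \S\ref{s:charm}.

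\section{Stationary dynamics}\label{s:stat}

In this section and the next, $\mu$ is a generating measure on a countable group $\Gamma$, and $\Gamma^+$ is the monoid generated by $\supp\mu$. We write $w_n=g_1\cdots g_n$, where $\omega=(g_1,g_2,\dots)$ is a sequence of independent elements of law $\mu$.

When $\Gamma$ acts by automorphisms on a countable group $N$, it acts on $\Tr(N)$ by $(\gamma\varphi)(x)=\varphi(\gamma^{-1}x)$. By Thoma's theorem \cite{Thoma}, each trace is the barycenter of a unique probability measure on $\Ch(N)$. Thus $\Ch(N)$ is $\mu$-stiff exactly when every $\mu$-stationary trace is invariant. For abelian $N$ we have $\Ch(N)=\hat N$. The three lemmas below are standard.

\begin{lem}\label{l:basic}
\begin{enumerate}
\item A stationary vector in a unitary representation of $\Gamma$ is invariant.
\item A stationary probability measure on a countable $\Gamma$-set is carried by finite orbits.
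\item An action on a Polish space which factors through a continuous action of a compact group is stiff.
\end{enumerate}
\end{lem}

\begin{proof}
The first item is strict convexity. For the second, the atoms of maximal mass form a finite invariant set; remove it and repeat. For the third, apply the first item in $L^2$ of the compact group to the continuous functions $k\mapsto\int f(kx)\,d\nu(x)$, with $f$ bounded and continuous.
\end{proof}

Let $\Gamma_0\lhd\Gamma$ have finite index. The first time $\tau\ge1$ with $w_\tau\in\Gamma_0$ has finite expectation. The law $\mu_0$ of $w_\tau$ is the \emph{hitting measure}. By Wald's identity, a non-negative subadditive function which is $\mu$-integrable is also $\mu_0$-integrable.

\begin{lem}\label{l:index}
The set $\Gamma^+\cap\Gamma_0$ generates $\Gamma_0$, and $\mu_0$ is generating. If $\Ch(N)$ is $\mu_0$-stiff then it is $\mu$-stiff.
\end{lem}

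\begin{proof}
The monoid generated by $\supp\mu_0$ is $\Gamma^+\cap\Gamma_0$. Let $\Delta$ be the group it generates and let $k=[\Gamma:\Gamma_0]$. For $g\in\Gamma^+$ and $h\in\Gamma^+\cap\Gamma_0$, the elements $g^k$, $ghg^{k-1}$ and $g^{k-1}hg$ lie in $\Delta$. Hence $\Delta$ is normal and $\Gamma^+$ maps onto $\Gamma/\Delta$, which forces $\Delta=\Gamma_0$.

A $\mu$-stationary trace $\varphi$ is $\mu_0$-stationary by optional stopping. If it is $\Gamma_0$-invariant, then each function $\gamma\mapsto(\gamma\varphi)(x)$ is harmonic on the finite group $\Gamma/\Gamma_0$, hence constant.
\end{proof}

\begin{lem}[Furstenberg, Guivarc'h--Raugi \cite{GR}]\label{l:mart}
Let $\varphi\in\Tr(N)$ be stationary. Almost surely there is a trace $\varphi_\omega$ such that $w_ng\varphi\to\varphi_\omega$ for every $g\in\Gamma^+$. Moreover $\E\varphi_\omega=\varphi$.
\end{lem}

\begin{proof}
Fix $x\in N$ and put $F(\gamma)=(\gamma\varphi)(x)$. The bounded martingale $F(w_n)$ converges, and for each $k$
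\[
\sum_n\E\sum_g\mu^{*k}(g)\,|F(w_ng)-F(w_n)|^2=\sum_n\big(\E|F(w_{n+k})|^2-\E|F(w_n)|^2\big)\le k.\qedhere
\]
\end{proof}

\section{Characters}\label{s:char}

Recall that extending a positive-definite function from a subgroup by zero preserves positive-definiteness.

\subsection{Extensions with finite orbits}

\begin{lem}\label{l:orbits}
Let $N'\le N$ be a $\Gamma$-invariant subgroup such that all $\Gamma$-orbits in $N/N'$ are finite. A stationary trace $\varphi$ on $N$ whose restriction to $N'$ is invariant is itself invariant.
\end{lem}

\begin{proof}
For a coset $c=xN'$ and $b\in\C[c]$ we have $b^*b\in\C[N']$. Let $\mathcal H_c$ be the Hilbert space obtained from $\C[c]$ and the seminorm $\|b\|^2=\varphi(b^*b)$. For an orbit $O\subset N/N'$, the invariance of $\varphi|_{N'}$ makes the action of $\Gamma$ on $\bigoplus_{c\in O}\mathcal H_c$ unitary. Since $|\varphi(b)|^2\le\varphi(b^*b)$ and $O$ is finite, $\varphi$ defines a bounded functional on this space. This functional is stationary, so it is invariant by Lemma~\ref{l:basic}.
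\end{proof}

\subsection{Traces of nilpotent groups}

The next lemma is close to the approximation results of \cite{LV}.

\begin{lem}\label{l:finquot}
Every trace of a finitely generated nilpotent group $N$ is a pointwise limit of traces which factor through finite quotients.
\end{lem}

\begin{proof}
The set of such limits is closed and convex, so it suffices to treat a character $\chi$, which we may assume faithful. Then $\chi$ vanishes off the union $F$ of the finite conjugacy classes \cite{Howe,CM}. Let $F_0$ be the finite torsion subgroup of $N$. The group $F/F_0$ is the center of $N/F_0$, so $F$ has a torsion-free subgroup $Z$ of finite index which is central in $N$. The restriction $\chi|_Z$ is a homomorphism.

The restriction map $\widehat{F/F_0}\to\hat Z$ is open. Hence there are $\theta\in\widehat{F/F_0}$ arbitrarily close to $1$ for which $\theta\chi|_Z$ has finite order. Such a function $\theta\chi$, extended by zero, is a trace of $N$, and it factors through a quotient in which $F$ becomes finite.

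It remains to approximate a trace supported on a finite normal subgroup $F$. Choose decreasing normal subgroups $N_j$ of finite index with trivial intersection and $N_j\cap F=\{e\}$. Transport the trace to $FN_j/N_j$ and extend it by zero to $N/N_j$. These traces converge to the given one.
\end{proof}

We write $x\cdot y$ for the Baker--Campbell--Hausdorff product on a nilpotent Lie algebra over $\Q$.

\begin{prop}\label{p:linear}
For each $c$ there is an integer $m\ge1$ with the following property. Let $\fn$ be an additive subgroup of a rational nilpotent Lie algebra of class at most $c$, with $[\fn,\fn]\subset m\fn$. Then $\fn$ and $m\fn$ are groups under $x\cdot y$, and the restriction to $m\fn$ of any trace of $(\fn,\cdot)$ is positive-definite on $(m\fn,+)$.
\end{prop}

\begin{proof}
A Lie polynomial in $x,y$ which is homogeneous of degree at least $2$ has the form $[\alpha',x]+[\beta',y]$. By induction on the degree, there are therefore elements $\alpha,\beta$ of the free nilpotent rational Lie algebra of class $c$ on $x,y$ with
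\[
x\cdot y=e^{\ad\alpha}x+e^{\ad\beta}y .
\]
The map $\Phi(x,y)=(e^{\ad\alpha}x,e^{\ad\beta}y)$ is the identity up to terms of degree at least $2$, so it has an inverse of the same kind. Let $m$ be a common denominator for the coefficients of $x\cdot y$, $\alpha$, $\beta$, $\Phi$ and $\Phi^{-1}$.

Since $[\fn,\fn]\subset m\fn$, the product and the maps $\Phi^{\pm1}$ preserve $\fn$ and $m\fn$, and they descend modulo $q\fn$ for every integer $q$. For $x,y\in m\fn$ we have $\alpha(x,y),\beta(x,y)\in\fn$. So the two coordinates of $\Phi(x,y)$ are conjugate to $x$ and $y$ in $(\fn,\cdot)$.

Any finite subset of $\fn$ lies in a finitely generated additive subgroup closed under $\frac1m[\ ,\ ]$, so we may assume that $\fn$ is finitely generated. The subgroup $q\fn$ consists of $q$-th powers. By Lemma~\ref{l:finquot} we may thus assume that the trace $\varphi$ factors through $\fn/q\fn$ for some multiple $q$ of $m$.

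Put $Q=m\fn/q\fn$. The bijection $\Phi$ of $Q\times Q$ shows that the convolutions of $(Q,\cdot)$ and $(Q,+)$ agree on functions invariant under conjugation by $\fn$. Both groups have the involution $f^*(x)=\overline{f(-x)}$. The positive square root $f$ of $\varphi|_Q$ in the group algebra of $(Q,\cdot)$ is invariant under conjugation by $\fn$. Hence $\varphi|_Q=f*f^*$ for the additive convolution as well.
\end{proof}

\section{Stiffness of $S$-arithmetic groups}\label{s:stiff}

\subsection{The abelian case}

In this subsection and the next, $V=\Q^d$ and $\bL\le\GL(V)$ is a connected semisimple $\Q$-group. Let $D\subset\End(V)$ be the $\Q$-span of $\bL(\Q)$, or equivalently of any Zariski dense subgroup. It is a semisimple algebra, on which $\bL(\Q)$ acts by left multiplication. Its center $R$ is a product of number fields, and a \emph{place of $R$} means a place of one of them.

Let $M$ be an $R$-module of finite dimension and let $M^*=\Hom_\Q(M,\Q)$. Then $\hat M=(M^*\otimes\mathbb A)/M^*$, where $\mathbb A$ is the ring of rational ad\`eles, and $M^*\otimes\mathbb A$ is a restricted product over the places of $R$. For a set $T$ of places, let $\hat M_T$ be the set of characters having a representative which vanishes at every $v\in T$. This is a Borel subgroup, and it is respected by pullback along $R$-linear maps. On a factor of $R$ with a place in $T$, such a representative is unique. It follows that
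\begin{equation}\label{e:cap}
\hat M_T=\bigcap\{\hat M_{T_0}: T_0\subset T\text{ finite}\}.
\end{equation}

For a Zariski dense subgroup $\Delta\le\bL(\Q)$, let $T(\Delta)$ be the set of places $v$ such that $\Delta$ is unbounded in $D_v=D\otimes_RR_v$. If all cyclic subgroups of $\Delta$ are bounded in $D_v$ then the traces of its elements are bounded, and so is $\Delta$, since the trace form is non-degenerate. Thus each $v\in T(\Delta)$ is detected by a single element.

We use the $S$-adic form of the theorem of Benoist and Quint.

\begin{thm}[{\cite[\S2]{BQ}}]\label{t:BQ}
Let $H=\prod_pH_p$ be a finite product of groups of $\Q_p$-points of linear algebraic groups, with $p=\infty$ allowed, and let $\Sigma<H$ be a lattice. Let $\eta$ be a finitely supported probability measure on $H$, generating a group $\Delta$. Assume that for each $p$ the Zariski closure of $\Ad\Delta$ in $\GL(\operatorname{Lie}H_p)$ is connected and semisimple, and that $\Delta$ is unbounded in each of its $\Q_p$-simple quotients. Then every ergodic $\eta$-stationary probability measure on $H/\Sigma$ is $\Delta$-invariant, and its stabilizer in $H$ is transitive on its support.
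\end{thm}

\begin{prop}\label{p:BQ}
Let $\Delta\le\bL(\Q)$ be finitely generated and Zariski dense. There is a normal subgroup $\Delta_0$ of finite index such that, for every finitely supported generating measure $\eta$ on $\Delta_0$ and every $\eta$-stationary probability measure $\kappa$ on $\hat D$,
\[
\Big|\int x(1)\,d\kappa(x)\Big|\le\kappa\big(\hat D_{T(\Delta)}\big).
\]
\end{prop}

\begin{proof}
We first remove the compact factors, which Theorem~\ref{t:BQ} does not allow. Choose a finite set $\cP\ni\infty$ of places of $\Q$ with $\Delta\subset\bL(\Z_\cP)$, where $\Z_\cP$ is the ring of $\cP$-integers. Let $\Theta$ be a torsion-free normal subgroup of finite index in $\bL(\Z_\cP)$. Put $G=\prod_{p\in\cP}\bL(\Q_p)$. Let $G_1\le G$ be the product of the almost simple local factors along which $\Delta$ is unbounded, and let $G_2$ be the product of the others. Then $G_1G_2$ is normal of finite index in $G$. Set $\Delta_0=\Delta\cap\Theta\cap G_1G_2$.

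Write each $s\in\supp\eta$ as $s_1s_2$ with $s_i\in G_i$. The elements $s_2$ generate a dense subgroup of a compact group $C\le G_2$. The elements $s_1$ generate a group $\Delta_1$ which is Zariski dense in $G_1$ at each $p$, and unbounded in each simple factor.

Let $A\subset D$ be the $\Z_\cP$-span of $\Theta$ and let $A^*\subset D^*$ be the dual lattice. Put
\[
U_p=D^*\otimes\Q_p,\qquad U=\prod_{p\in\cP}U_p,\qquad X=\hat A=U/A^*,
\]
and let $U_c\subset U$ be the space of $G_1$-fixed vectors. Every $v\in T(\Delta)$ lies over $\cP$, and the $v$-component of $U_c$ is zero. Indeed, otherwise this component is a faithful module over the simple algebra $D_v$, so $G_1$ is trivial in $D_v$ and $\Delta_0\subset G_1C$ is bounded there. Consequently a character of $D$ belongs to $\hat D_{T(\Delta)}$ as soon as its restriction to $A$ lies in
\[
X_c=(U_c+D^*)/A^*.
\]

Let $s\in\supp\eta$ act on $C\times X$ by $(k,x)\mapsto(ks_2^{-1},sx)$. The product of the Haar measure with the image of $\kappa$ is stationary. By ergodic decomposition it suffices to prove the following: \emph{an ergodic stationary measure $\sigma$ on $C\times X$ either satisfies $\int x(1)\,d\sigma=0$ or is carried by $C\times X_c$.}

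The group $\Sigma=\Theta\ltimes A^*$ is a lattice in $H=G\ltimes U$. As $C\cap\Theta$ is trivial, the map $(k,x)\mapsto kx\Sigma$ embeds $C\times X$ in $H/\Sigma$. Under this embedding the action of $s$ becomes left translation by $s_1$, and
\begin{equation}\label{e:act}
uk'\,(k,x)=\big(k'k,\;x+(k'k)^{-1}u\big)\qquad(u\in U,\ k'\in C).
\end{equation}
By Theorem~\ref{t:BQ}, the stabilizer $J\le H$ of $\sigma$ contains $\Delta_1$ and is transitive on $\supp\sigma$. The closed subgroup $W=J\cap U$ is $\Delta_1$-invariant. Let $W_0$ be the sum of all $\Q_p$-lines, $p\in\cP$, contained in $W$. It is $G_1$-invariant.

\emph{Case a: $W_0\ne0$.} For $k\in C$ let $I_k\subsetneq D$ be the rational subspace annihilated by $k^{-1}W_0$. We have $I_{ks_2^{-1}}=sI_k$, and $D$ has countably many subspaces. By Lemma~\ref{l:basic}, almost every $I_k$ has a finite $\Delta_0$-orbit. As $\bL$ is connected, $I_k$ is then a proper left ideal, so $1\notin I_k$. By \eqref{e:act}, the conditional measure of $\sigma$ over $k$ is invariant under translation by $k^{-1}W_0$. The character $x\mapsto x(1)$ is non-trivial on this group. Hence $\int x(1)\,d\sigma=0$.

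\emph{Case b: $W_0=0$.} Then $W$ is totally disconnected, so it has a compact open subgroup, which is the product of its intersections with the $U_p$, $p<\infty$. For $p<\infty$ the closed $\Z_p$-module $W\cap U_p$ contains no line, so it is compact. Thus $\Delta_1$ is bounded on its span, and $G_1$ acts trivially there. We conclude that a neighborhood of $0$ in $W$ lies in $U_c$.

The group $J$ preserves $\supp\sigma\subset C\times X$, and $C$ is open in $C\Theta$. So an element $l\in J$ close to the identity has the form $uk'$ with $u\in U$ and $k'\in C$. For $s\in\supp\eta$ the commutator $s_1ls_1^{-1}l^{-1}=s_1u-u$ is a small element of $W$, hence lies in $U_c$. Complete reducibility gives $u\in U_c$. By \eqref{e:act} and the transitivity of $J$, the projection of $\sigma$ to $X$ is carried by countably many cosets of the image of $U_c$.

By Lemma~\ref{l:basic}, each coset of positive measure has a finite orbit. If $u\in U$ represents such a coset, then $(\delta-1)u\in U_c+D^*$ for all $\delta$ in a finite index subgroup of $\Delta_0$. The $\Q$-span of these operators $\delta-1$ is an ideal in a semisimple algebra. It therefore contains an idempotent $e$ whose kernel is the space of $\bL$-fixed vectors. Hence $u=eu+(1-e)u\in U_c+D^*$, and $\sigma$ is carried by $C\times X_c$.
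\end{proof}

\subsection{Proof of Theorem~\ref{C}}

Extending positive-definite functions by zero, we may assume $A=V$. By Lemma~\ref{l:index} we may assume that the Zariski closure $\bL$ of $\Gamma$ is connected. Put $T=T(\Gamma)$.

Some finite subset of $\supp\mu$ generates a Zariski dense subgroup. Indeed, choose one for which the Zariski closure has maximal dimension. The identity component of this closure is normal in $\bL$. The image of $\Gamma$ in the quotient is a locally finite group of rational matrices, hence finite, so the quotient is trivial.

Let $\nu$ be a stationary measure on $\hat V$, with Fourier transform $\varphi$. For $x\in\hat V$ set
\[
V_x=\{a\in V:\text{ the character }r\mapsto x(ra)\text{ lies in }\hat R_T\}.
\]
This is an $R$-submodule, and $V_{\gamma x}=\gamma V_x$ because $\Gamma$ commutes with $R$. The main step is the inequality
\begin{equation}\label{e:key}
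|\varphi(a)|\le\nu\{x:a\in V_x\}\qquad(a\in V).
\end{equation}

Fix $a$, and fix a sequence $\omega$ as in Lemma~\ref{l:mart}. Let $\nu_\omega$ be the measure corresponding to $\varphi_\omega$. The functions $z\mapsto\varphi(zw_n^{-1}a)$ are positive-definite on the additive group $D$. Let $\psi$ be a pointwise limit of a subsequence. For $g\in\Gamma^+$ and $r\in R$, along this subsequence,
\begin{equation}\label{e:const}
(g\psi)(r)=\lim\varphi(g^{-1}w_n^{-1}ra)=\lim(w_ng\varphi)(ra)=\varphi_\omega(ra).
\end{equation}
The right hand side does not depend on $g$. We are therefore free to average $\psi$ along a different random walk.

Let $T_0\subset T$ be finite. Choose a finite subset of $\supp\mu$ generating a Zariski dense group $\Delta$ with $T_0\subset T(\Delta)$, and take $\Delta_0$ from Proposition~\ref{p:BQ}. By Lemma~\ref{l:index}, $\Delta_0$ has a finitely supported generating measure $\eta$ with support in $\Gamma^+$. Let $\psi'$ be a limit point of $\frac1k\sum_{j=1}^k\eta^{*j}*\psi$. It is $\eta$-stationary, and $\psi'(r)=\varphi_\omega(ra)$ for $r\in R$ by \eqref{e:const}. Let $\kappa$ be the corresponding measure on $\hat D$. Its image in $\hat R$ is the law of $r\mapsto x(ra)$ under $\nu_\omega$. Proposition~\ref{p:BQ} gives
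\[
|\varphi_\omega(a)|=|\psi'(1)|\le\kappa(\hat D_{T_0})\le\nu_\omega\{x:(r\mapsto x(ra))\in\hat R_{T_0}\}.
\]
Let $T_0$ increase to $T$, use \eqref{e:cap}, and integrate over $\omega$. This proves \eqref{e:key}.

By Lemma~\ref{l:basic}, for $\nu$-almost every $x$ the subspace $V_x$ has a finite orbit, so it is $\Gamma$-invariant. We split $\nu$ into countably many stationary pieces accordingly, and assume that $V_x$ is almost surely equal to one invariant submodule $M$. By \eqref{e:key}, $\varphi$ vanishes off $M$. It remains to show that the image of $\nu$ in $\hat M$ is invariant. Since $M$ is a direct summand of a free $R$-module, this image is carried by $\hat M_T$.

Write $M=M_0\oplus M_1$, where $M_0$ corresponds to the factors of $R$ with no place in $T$. A finitely generated subgroup of $\Gamma$ acts on $M_0$ boundedly at all places, hence through a finite group. As one such subgroup is Zariski dense, $\Gamma$ acts trivially on $M_0$. On $M_1$ we take the unique representative vanishing on $T$. This gives an equivariant Borel injection
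\[
\hat M_T\longrightarrow\hat M_0\times\prod_{v\notin T}M_1^*\otimes_RR_v .
\]
On the target, $\Gamma$ acts through a compact group. Lemma~\ref{l:basic} finishes the proof.\qed

\begin{rem}
If $\Gamma\le\SL_d(\Z)$ is Zariski dense in $\SL_d$ and $d\ge2$, then $R=\Q$, $T=\{\infty\}$, and $M$ is $0$ or $V$. So for any generating $\mu$, the ergodic stationary measures on the torus are the Haar measure and the uniform measures on finite orbits.
\end{rem}

\subsection{Abelian extensions in positive characteristic}

Let $k_1,\dots,k_r$ be non-archimedean local fields. For each $i$ let $V_i$ be an irreducible finite dimensional representation of a countable group $\Gamma$ over $k_i$, with determinant $1$. Put $V=\prod_iV_i$. Let $\mu$ be a generating measure with $\sum_\gamma\mu(\gamma)\log\|\gamma\|_{V_i}<\infty$ for all $i$.

\begin{thm}\label{t:entropy}
Let $\Gamma$ act by automorphisms on a countable group $N$. Let $N'\lhd N$ be an invariant subgroup such that $A=N/N'$ embeds equivariantly as a discrete subgroup of $V$. Then a stationary trace on $N$ whose restriction to $N'$ is invariant is itself invariant.
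\end{thm}

In this subsection a \emph{subspace} of $V$ is a product of subspaces $W_i\le V_i$. A \emph{lattice} is a product of compact open submodules $L_i\le V_i$ over the rings of integers. Logarithms are to base $2$. The lattices carry the invariant metric $d(L,L')=\log[L+L':L\cap L']$, and $\sum_\gamma\mu(\gamma)d(\gamma L,L)<\infty$. Let $t$ be the map which divides each $V_i$ by a uniformizer of $k_i$. Fix a lattice $L_0$. A function $f$ on a family of subgroups is \emph{supermodular} if
\[
f(L)+f(L')\le f(L+L')+f(L\cap L').
\]

\begin{lem}\label{l:super}
Let $f$ be a Lipschitz supermodular function on the lattices with $f(L_0)=0$, and let $h$ be a constant. Assume that for all $L$
\[
f(tL)=f(L)+f(tL_0),\qquad\sum_\gamma\mu(\gamma)f(\gamma^{-1}L)=f(L)+h .
\]
Then $h\le0$.
\end{lem}

\begin{proof}
Supermodularity for the pair $L,t^mL_0$ gives
\begin{equation}\label{e:split}
f(L)\le f(L\cap t^mL_0)+f(L_0+t^{-m}L).
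\end{equation}
For a subspace $W$ put $L(W,m)=L_0+t^m(W\cap L_0)$ and $\delta_m(W)=f(L(W,m))$. Each $\delta_m$ is locally constant on the compact space of subspaces. By \eqref{e:split} the sequence $\delta_m$ is subadditive. Hence
\[
\delta=\lim_m\delta_m/m=\inf_m\delta_m/m
\]
exists and is upper semicontinuous.

Replacing $L_0$ by another lattice $L'$ moves $L(W,m)$ by $O(d(L_0,L'))$, uniformly in $W$ and $m$. This has two consequences. Taking $L'$ spanned by a basis adapted to two given subspaces, we see that $\delta$ is supermodular. Taking $L'=\gamma^{-1}L_0$ and using the first moment, we see that $\sum_\gamma\mu(\gamma)\delta(\gamma^{-1}W)=\delta(W)$.

For $I\subset\{1,\dots,r\}$ put $V_I=\prod_{i\in I}V_i$. Define $s_i$ by $s_i\dim V_i=\delta(V_{\{1,\dots,i\}})-\delta(V_{\{1,\dots,i-1\}})$. Supermodularity gives $\delta(V_I)\le\sum_{i\in I}s_i\dim V_i$, with equality for $V_I=V$. Let $\deg_iL$ be the signed length of the $i$-th component of $L$ relative to that of $L_0$. This function is $\Gamma$-invariant and satisfies the supermodular inequality with equality. So we may subtract $\sum_is_i\deg_i$ from $f$ without affecting the hypotheses. After doing so,
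\[
\delta(V_I)\le0\ \text{ for all }I,\qquad f(tL)=f(L)\ \text{ for all }L.
\]

The subspaces at which $\delta$ attains its maximum are closed under sums, by supermodularity. They are also closed under $\gamma^{-1}$ for $\gamma\in\supp\mu$, by harmonicity. The largest of them is therefore $\Gamma$-invariant, so it is some $V_I$. Thus $\delta\le0$ everywhere.

Let $\varepsilon>0$. Along powers of $2$ the continuous functions $\delta_m/m$ decrease to $\delta$. By compactness there is $m$ with $\delta_m\le\varepsilon m$ everywhere. Suppose $L_0\subset L\subset t^{\ell m}L_0$. Iterating \eqref{e:split} gives
\[
f(L)\le\sum_{j=0}^{\ell-1}f\big((L_0+t^{-jm}L)\cap t^mL_0\big).
\]
In a basis adapted to $L_0$ and $L$, each exponent $e$ of $L$ becomes $\min(\max(e-jm,0),m)$ in the $j$-th lattice. So, with at most $\sum_i\dim V_i$ exceptions, these lattices have the form $L(W,m)$. Hence $f(L)\le\varepsilon\ell m+O_\varepsilon(1)$. Since $f$ is $t$-invariant, we get $f(L)\le2\varepsilon\,d(L,L_0)+O_\varepsilon(1)$ for every lattice $L$. Therefore
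\[
nh=\E f(w_n^{-1}L_0)\le2\varepsilon n\sum_\gamma\mu(\gamma)d(\gamma L_0,L_0)+O_\varepsilon(1).
\]
Divide by $n$, let $n\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:entropy}]
Let $\nu$ be the measure on $\Ch(N)$ corresponding to the given trace $\varphi$. The compact group $\hat A$ acts on $\Ch(N)$ by pointwise multiplication. For a finite subgroup $F\le A$, let $\nu_F$ be the average of $\nu$ over the annihilator $F^\perp\le\hat A$. Its barycenter agrees with $\varphi$ on the preimage of $F$ and vanishes elsewhere. In particular the measure $\nu_0$ attached to the trivial subgroup is $\Gamma$-invariant. For $F\le F'$, the measure $\nu_F$ is an average of $[F':F]$ translates of $\nu_{F'}$, so $\nu_{F'}\le[F':F]\nu_F$.

Let $\KL$ denote relative entropy and put $I(F)=\KL(\nu_F\|\nu_0)$. The density $d\nu_F/d\nu_0$ is $F^\perp$-invariant. Hence
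\begin{equation}\label{e:chain}
I(F')-I(F)=\KL(\nu_{F'}\|\nu_F)\in\big[0,\log[F':F]\big]\qquad(F\le F').
\end{equation}
Averaging both arguments over $F^\perp$ does not increase relative entropy. So for any $F$ and $F'$
\[
\KL(\nu_{F+F'}\|\nu_{F'})\ge\KL(\nu_F\|\nu_{F\cap F'}).
\]
By \eqref{e:chain}, this says that $I$ is supermodular.

We have $(\gamma\nu)_F=\gamma(\nu_{\gamma^{-1}F})$, and stationarity gives $\nu_F=\sum_\gamma\mu(\gamma)(\gamma\nu)_F$. Since $\nu_0$ is invariant, it follows that
\begin{equation}\label{e:h}
\sum_\gamma\mu(\gamma)I(\gamma^{-1}F)-I(F)=\sum_\gamma\mu(\gamma)\KL\big((\gamma\nu)_F\|\nu_F\big)=:h(F).
\end{equation}
The quantity $h(F)$ is non-negative and non-decreasing in $F$. Let $h$ be its supremum.

For a lattice $L$ the group $A\cap L$ is finite. The function $L\mapsto I(A\cap L)$ is $1$-Lipschitz by \eqref{e:chain}. It is supermodular, because $I$ is supermodular and monotone. Using a Banach limit, define
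\[
f(L)=\operatorname*{LIM}_{n\to\infty}\big(I(A\cap t^nL)-I(A\cap t^nL_0)\big).
\]
Then $f$ is Lipschitz and supermodular, and shift invariance gives $f(tL)=f(L)+f(tL_0)$. Apply \eqref{e:h} to the groups $A\cap t^nL$, which exhaust $A$. The terms $I(\gamma^{-1}F)-I(F)$ are bounded by the integrable function $d(\gamma^{-1}L,L)$, uniformly in $n$. So $h$ is finite and $\sum_\gamma\mu(\gamma)f(\gamma^{-1}L)=f(L)+h$.

Lemma~\ref{l:super} gives $h=0$. Thus $(\gamma\nu)_F=\nu_F$ for all $F$ and all $\gamma\in\supp\mu$. As the finite subgroups exhaust $A$, we conclude that $\gamma\varphi=\varphi$.
\end{proof}

\subsection{The amenable radical of $S$-arithmetic groups}\label{ss:rad}

We return to the group $\bG$ of the introduction and an $S$-arithmetic subgroup $\Lambda$. Let $\bL$ be the product of the $S$-isotropic almost $K$-simple factors of the reductive group $\bG/\bU$. Let $\bH$ be the adjoint group of $\bL$, and let $\pi:\bG\to\bH$ be the natural map. For function fields, let $\bG_1\le\bG$ be the preimage of $\bL$. For number fields, let $\bG_1\cong\bL$ be a Levi $K$-subgroup of this preimage.

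For finite $S$ we use the following standard facts (see \cite[Chapter I, \S3]{Mar}). Central isogenies of semisimple groups preserve $S$-arithmeticity. An $S$-arithmetic subgroup of $\bL$ is Zariski dense, and for number fields it remains so after restriction of scalars to $\Q$. An $S$-arithmetic subgroup of $\bH$ is a lattice in $\prod_{v\in S}\bH(K_v)$, and it has trivial amenable radical.

\begin{lem}\label{l:rad}
Let $S$ be finite. Then $\pi(\Lambda)$ and $\pi(\Lambda\cap\bG_1(K))$ are $S$-arithmetic subgroups of $\bH$, and $\Rad(\Lambda)=\Lambda\cap\ker\pi$.
\end{lem}

\begin{proof}
A $K$-morphism of varieties between algebraic groups which preserves the identity maps a deep enough congruence subgroup into the $S$-integral points. This applies to $\pi$. Since $\bU$ is split, $\bG_1\to\bL$ has a section as a morphism of $K$-varieties, and it applies to this section too. So the image of $\Lambda\cap\bG_1(K)$ is $S$-arithmetic in $\bL$, hence in $\bH$. The first assertion follows.

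The kernel of $\bG/\bR\to\bH$ has a compact group of $K_v$-points for each $v\in S$. Hence $\Lambda\cap\ker\pi$ has finite image in $\bG/\bR$, and it is amenable. The quotient $\pi(\Lambda)$ has trivial amenable radical.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

Put $N=\Rad(\Lambda)$, $N_u=\Lambda\cap\bU(K)$ and $\Delta=\Lambda\cap\bG_1(K)$. By Lemma~\ref{l:rad}, $\Delta N$ has finite index in $\Lambda$. Passing to its normal core by Lemma~\ref{l:index}, we may assume $\Lambda=\Delta N$.

As $N$ acts trivially on $\Tr(N)$, we may replace $\mu$ by a measure on $\Delta$ with the same image in $\Lambda/N$. We choose one whose support is a union of cosets of $\Delta\cap N$, so that it generates $\Delta$. These steps preserve finiteness of the first moment, since $N$ has finite image in $\bG/\bR$.

Modulo $\bU$, a commutator of an element of $\Delta$ with an element of $N$ lies in the finite center of $\bL$. So $\Delta$ has finite orbits on $N/N_u$. By Lemma~\ref{l:orbits} it suffices to show that a stationary trace $\varphi$ on $N_u$ is $\Delta$-invariant.

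\paragraph{Case a: $K$ is a number field.}
Identify $\bU(K)$ with its Lie algebra $\mathfrak u$, and take $m$ from Proposition~\ref{p:linear}. The $\cO_S$-span of $N_u$ is a finitely generated $\Delta$-invariant module. Let $\fn$ be its multiple by a sufficiently divisible integer, so that $[\fn,\fn]\subset m\fn$. Then $\fn$ and its integer multiples are $S$-arithmetic subgroups of $\bU$. As $k\fn$ consists of $k$-th powers, we may also assume $\fn\subset N_u$.

By Proposition~\ref{p:linear}, $\varphi|_{m\fn}$ is a stationary positive-definite function on the additive group $m\fn$. The Zariski closure of $\Delta$ in $\GL_\Q(\mathfrak u)$ is semisimple, so $\varphi|_{m\fn}$ is invariant by Theorem~\ref{C}. Since $m\fn$ has finite index in $N_u$, Lemma~\ref{l:orbits} shows that $\varphi$ is invariant.

\paragraph{Case b: $K$ is a function field.}
Choose a $\bG$-invariant flag $(E_i)$ in $K^n$ such that $\bU$ acts trivially on its successive quotients. Let $N_j$ be the group of $x\in N_u$ with $(x-1)E_i\subset E_{i-j}$ for all $i$. The map $x\mapsto x-1$ embeds $N_j/N_{j+1}$ equivariantly into the $\bL$-module
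\[
\bigoplus_i\Hom(E_i/E_{i-1},\,E_{i-j}/E_{i-j-1}).
\]
The image lies in a finitely generated $\cO_S$-submodule. Over a finite extension $K'/K$, these modules have composition series with absolutely irreducible factors.

Refining the filtration $(N_j)$ accordingly, we obtain a finite $\Delta$-invariant subnormal series of $N_u$. Each of its quotients embeds in a finitely generated $\cO_S$-submodule of an absolutely irreducible representation $E$ of $\bL$ over $K'$. It is therefore discrete in $\prod_wE\otimes_{K'}K'_w$, where $w$ runs over the places above $S$. Each factor of this product is $\Delta$-irreducible by Zariski density, and has determinant $1$. The adjoint representation of $\bL$ is a finite morphism, so norms in $E$ are polynomially bounded by norms in $\Ad$. Thus Theorem~\ref{t:entropy} applies to each step of the series. By induction from the trivial subgroup, $\varphi$ is invariant.\qed

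\subsection{Proof of Proposition~\ref{D}}

Put $\cO=\F_p[t]$, $K=\F_p(t)$, $\T=\F_p((1/t))/\cO\cong\hat\cO$ and $\Gamma=\SL_n(\cO)$. Let $E$ be the quotient of $M_n(\cO)$ by the scalars, with the conjugation action. The dual of $\mathfrak{sl}_n(\cO)$ is $X=\T\otimes_\cO E$. The group $\Rad(\Lambda)$ is the direct product of $\mathfrak{sl}_n(\cO)$ and the center of $\Gamma$. It is therefore enough to find a measure whose support generates $\Gamma$ as a semigroup and for which $X$ is not stiff. We then lift it to $\Lambda$ with full support on the fibers.

\paragraph{Step 1: the span of $\Gamma$.}
Since $p\mid n$, the trace is defined on $E$. Its kernel $E'$ in $E\otimes K$ is a non-trivial absolutely irreducible $\SL_n$-module. It has no invariant complement, as a matrix fixed modulo scalars is scalar. So the $K$-span of $\Gamma$ maps onto $\End(E')\times K$ and is not semisimple. It therefore consists of all endomorphisms preserving $E'$.

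Let $e_{ij}$ be the matrix units. The map $e:Y\mapsto\tr(Y)e_{11}$ is a $K$-linear combination of elements of $\Gamma$ whose coefficients sum to $1$. The map $Y\mapsto\tr(Y)e_{12}$ is one whose coefficients sum to $0$. From the latter, the trace of any $\Gamma$-fixed point of $X$ is an $\cO$-torsion element of $\T$.

\paragraph{Step 2: a contracting sequence.}
Enumerate the linear forms $\ell_i:\End(E)\to\cO$ which are not constant on $\Gamma$. By Zariski density, choose $\gamma_j\in\Gamma$ with $\ell_i(\gamma_j)\ne\ell_i(\gamma_{j'})$ for all $i,j'<j$. For $\theta\in\T$, consider the empirical measures of the sequence $\theta\otimes(\gamma_j-e)$ in the compact group $\T\otimes\End(E)$.

By orthogonality, their Fourier coefficients at each $\ell_i$ tend to $0$ in $L^2(d\theta)$. At all other forms the coefficients equal $1$, by Step 1. So, along a subsequence and for almost every $\theta$, these measures converge to the Haar measure of a closed subgroup. In particular the sequence comes arbitrarily close to $0$.

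Fix such a $\theta$ which is not $\cO$-torsion, and put $x_0=\theta\otimes e_{11}$. We obtain $u_j\in\Gamma$ with
\[
u_j\gamma x_0\to x_0\qquad\text{for every }\gamma\in\Gamma .
\]
All points of $\overline{\Gamma x_0}$ have trace $\theta$, so none of them is fixed.

\paragraph{Step 3: the random walk.}
Fix a metric on $X$. Declare the elements of a finite symmetric generating set of $\Gamma$ to be the letters of level $1$. For $k\ge2$, use Step 2 to choose one letter $s_k$ of level $k$ with
\[
\dist(gs_kg'x_0,\,gx_0)\le2^{-k}
\]
whenever $g$ and $g'$ are products of at most $k^2$ letters of lower level. A step of the walk picks level $k$ with probability $1/(k(k+1))$, and then a uniform letter of that level.

A step has level at least $k$ with probability $1/k$. By the Borel--Cantelli lemma, almost surely the following holds for all large $k$: the first two steps of level at least $k$ occur by time $k^2$, and they do not both have level exactly $k$.

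Hence, if $j$ is large and $k$ is the highest level seen by time $j$, then $w_j=gs_kg'$ with $g,g'$ as above. Here $g$ is the position of the walk just before its latest record level. Since record levels increase strictly, $w_jx_0$ converges almost surely to a point $x(\omega)$.

The law $\nu$ of $x(\omega)$ is stationary. The measure $w_j\nu$ is the conditional law of $x(\omega)$ given the first $j$ steps, so it converges to the point mass at $x(\omega)$. If $\nu$ were invariant, it would be a point mass at a fixed point in $\overline{\Gamma x_0}$. There is no such point.\qed

\section{Charmenability of $S$-arithmetic groups}\label{s:charm}

\subsection{A criterion for charmenability}

We quote the criterion of \cite[\S4]{BBHP} in the form given in \cite[\S5.1]{BV}. The operator algebraic terms in its first condition are defined there. We use that condition only through Theorem~\ref{t:dich}.

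\begin{criterion}\label{crit}
Let $\Lambda$ be a countable group, let $\Gamma=\Lambda/\Rad(\Lambda)$, and let $B$ be an amenable and metrically ergodic Lebesgue $\Gamma$-space. Then $\Lambda$ is charmenable provided that
\begin{enumerate}
\item each separable, ergodic and faithful $(\Gamma,L^\infty(B))$-von Neumann algebra is invariant or $\Gamma$-singular, and
\item each measurable $\Lambda$-equivariant map $B\to\PD_1(\Rad(\Lambda))$ is essentially constant.
\end{enumerate}
\end{criterion}

Let $S$ be finite and let $\Gamma$ be an $S$-arithmetic subgroup of an adjoint $K$-simple group $\bH$ of $S$-rank at least $2$. Let $B$ be the quotient of $H=\prod_{v\in S}\bH(K_v)$ by a product of minimal parabolic subgroups, with its invariant measure class.

\begin{thm}[\cite{BH,BBHP,BBH}]\label{t:dich}
The $\Gamma$-space $B$ is amenable and metrically ergodic, and it satisfies the first condition of Criterion~\ref{crit}.
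\end{thm}

If $H$ has one non-compact simple factor, this comes from the noncommutative Nevo--Zimmer theorem, see \cite[Theorem C and the proof of Theorem A]{BBH}. If it has several, it is established in the proof of \cite[Proposition 6.1]{BBHP}, after writing $\bH$ as a restriction of scalars of an absolutely simple group. See also the account in \cite[\S5.2]{BV}.

To verify the second condition we need a discretization with a moment bound.

\begin{lem}\label{l:furst}
There are a generating measure $\mu$ on $\Gamma$, with a finite first moment if $K$ is a function field, and a $\mu$-stationary probability measure $\nu_B$ in the measure class of $B$. Moreover, if $f\in L^\infty(B)$ and $\int f\,d\gamma\nu_B$ does not depend on $\gamma\in\Gamma$, then $f$ is essentially constant.
\end{lem}

\begin{proof}
For number fields, $\mu$ and $\nu_B$ are given by \cite[Proposition VI.4.1]{Mar}.

For function fields, let $C<H$ be a compact open subgroup which is transitive on $B$, and let $\nu_B$ be the $C$-invariant probability measure. Let $y_n$ be the right random walk on $H$ whose steps are uniform on a compact symmetric bi-$C$-invariant generating set containing $C$. Then $y_n\nu_B$ is a martingale. The walk induces an irreducible Markov chain on the countable set $\Gamma\backslash H/C$. This chain has a stationary probability measure, because $\Gamma$ is a lattice. So the first time $\tau\ge1$ with $y_\tau\in\Gamma C$ has finite expectation.

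Let $\mu$ be the law of a uniform element of the finite set $\Gamma\cap y_\tau C$. Cutting paths at their visits to $\Gamma C$ shows that $\mu$ is generating. Optional stopping gives $\mu*\nu_B=\nu_B$. Since $\log\|\Ad y_\tau\|=O(\tau)$, the first moment is finite.

In both cases the $\Gamma$-space $B$ is mean proximal \cite[Chapter VI, \S3]{Mar}, so $w_n\nu_B$ converges almost surely to a point mass at some $b(\omega)$. Then $b(\omega)$ has law $\nu_B$, and $w_n\nu_B$ is its conditional law given the first $n$ steps. Hence $\int f\,dw_n\nu_B\to f(b(\omega))$ almost surely. This proves the last assertion.
\end{proof}

Infinite sets of places are handled by the following permanence property (compare \cite[\S3]{BBHP}).

\begin{lem}\label{l:union}
Let $\Lambda$ be an increasing union of charmenable subgroups $\Lambda_j$ with $\Rad(\Lambda_j)\subset\Rad(\Lambda)$. Then $\Lambda$ is charmenable.
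\end{lem}

\begin{proof}
A non-empty invariant compact convex subset of $\PD_1(\Lambda)$ contains, for each $j$, a function whose restriction to $\Lambda_j$ is a trace. Any limit point of these functions is a trace.

Let $\varphi$ be a character, with factor $M$, and let $M_j\subset M$ be generated by $\Lambda_j$. Let $z_j$ be the largest central projection of $M_j$ such that $M_jz_j$ is amenable. Amenability passes to subalgebras of tracial von Neumann algebras, so $z_{j+1}\le z_j$. The limit of the $z_j$ is central in $M$, so it is $0$ or $1$.

If it is $1$, then every $M_j$ is amenable, and so is $M$. Suppose it is $0$. In the decomposition of $\varphi|_{\Lambda_j}$ into characters, those with an amenable von Neumann algebra have mass at most $\varphi(z_j)$ \cite[\S2.1]{BBHP}. The others vanish off $\Rad(\Lambda)$. So $|\varphi(g)|\le\lim_j\varphi(z_j)=0$ for $g\notin\Rad(\Lambda)$.
\end{proof}

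\subsection{Proof of Theorem~\ref{A}}

Let $\Lambda$ be $S$-arithmetic and let $\pi:\bG\to\bH$ be as in \S\ref{ss:rad}.

\paragraph{Necessity.}
Normal subgroups of a charmenable group are amenable or co-amenable \cite[Proposition 3.3]{BBHP}. If $\bH$ has at least two $K$-simple factors, the kernel of the projection of $\Lambda$ to one of them is neither.

Suppose the $S$-rank is $1$. Then $S$ is finite, since $\bH$ is isotropic at almost all places. The group $\Gamma=\pi(\Lambda)$ acts properly and non-elementarily on a rank one symmetric space or on a tree, so it is SQ-universal \cite[\S8]{DGO}. In particular it has a quotient which is neither amenable nor linear. The kernel of this quotient is non-trivial, hence non-amenable, since $\Rad(\Gamma)$ is trivial. Its preimage in $\Lambda$ is neither amenable nor co-amenable.

\paragraph{Sufficiency for finite $S$.}
By Lemma~\ref{l:rad}, $\Gamma=\Lambda/\Rad(\Lambda)$ is an $S$-arithmetic subgroup of $\bH$. If the $S$-rank is $0$ then $\bH$ is trivial, so $\Lambda$ is amenable and hence charmenable. Otherwise $\bH$ is $K$-simple of $S$-rank at least $2$. By Theorem~\ref{t:dich}, only the second condition of Criterion~\ref{crit} has to be checked.

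Let $\theta:B\to\PD_1(\Rad(\Lambda))$ be measurable and equivariant. Since $\Rad(\Lambda)$ acts trivially on $B$, almost all values of $\theta$ are traces. Take $\mu$ and $\nu_B$ from Lemma~\ref{l:furst}, and lift $\mu$ to a generating measure on $\Lambda$. The trace $\varphi=\int\theta\,d\nu_B$ is stationary, hence invariant by Theorem~\ref{B}. Thus $\int\theta\,d\gamma\nu_B=\varphi$ for every $\gamma\in\Gamma$. By Lemma~\ref{l:furst}, $\theta$ is essentially constant.

\paragraph{Sufficiency for infinite $S$.}
Exhaust $S$ by increasing non-empty finite sets $S_j$ containing the archimedean places. Let $\Lambda_j$ be the subgroup of elements of $\Lambda$ which lie in $\GL_n(\cO_v)$ for every $v\in S\setminus S_j$, where $\cO_v$ is the valuation ring of $K_v$. Then $\Lambda_j$ is $S_j$-arithmetic and $\Lambda=\bigcup_j\Lambda_j$.

For large $j$, every simple factor of $\bG/\bR$ has $S_j$-rank at least $2$. So $\Lambda_j$ is charmenable by the finite case, and $\Rad(\Lambda_j)=\Lambda_j\cap\ker\pi$. The union of these radicals is $\Lambda\cap\ker\pi$, an amenable normal subgroup of $\Lambda$. Lemma~\ref{l:union} shows that $\Lambda$ is charmenable.\qed

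\begin{thebibliography}{BBHP22}\small

\bibitem[BBH23]{BBH} U. Bader, R. Boutonnet, C. Houdayer. Charmenability of higher rank arithmetic groups. \emph{Ann. H. Lebesgue} 6 (2023), 297--330.

\bibitem[BBHP22]{BBHP} U. Bader, R. Boutonnet, C. Houdayer, J. Peterson. Charmenability of arithmetic groups of product type. \emph{Invent. Math.} 229 (2022).

\bibitem[BV22]{BV} U. Bader, I. Vigdorovich. Charmenability and stiffness of arithmetic groups. arXiv:2208.07347.

\bibitem[BF20]{BF} B. Bekka, C. Francini. Characters of algebraic groups over number fields. arXiv:2002.07497.

\bibitem[B\'eH24]{BeH} T. B\'enard, W. He. Multislicing and effective equidistribution for random walks on some homogeneous spaces. Preprint, 2024.

\bibitem[BdS21]{BdS} T. B\'enard, N. de Saxc\'e. Random walks with bounded first moment on finite-volume spaces. arXiv:2111.14187.

\bibitem[BQ13]{BQ} Y. Benoist, J.-F. Quint. Stationary measures and invariant subsets of homogeneous spaces (II). \emph{J. Amer. Math. Soc.} 26 (2013), 659--734.

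\bibitem[BFLM11]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes. Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus. \emph{J. Amer. Math. Soc.} 24 (2011), 231--280.

\bibitem[BH21]{BH} R. Boutonnet, C. Houdayer. Stationary characters on lattices of semisimple Lie groups. \emph{Publ. Math. IH\'ES} 133 (2021), 1--46.

\bibitem[BS08]{BS} M. Boyarchenko, M. Sabitova. The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem. \emph{Israel J. Math.} 165 (2008).

\bibitem[CM84]{CM} A. Carey, W. Moran. Characters of nilpotent groups. \emph{Math. Proc. Cambridge Philos. Soc.} 96 (1984), 123--137.

\bibitem[DGO17]{DGO} F. Dahmani, V. Guirardel, D. Osin. Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. \emph{Mem. Amer. Math. Soc.} 245 (2017).

\bibitem[EL]{EL} A. Eskin, E. Lindenstrauss. Random walks on locally homogeneous spaces. Preprint.

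\bibitem[FHTV19]{FHTV} J. Frisch, Y. Hartman, O. Tamuz, P. Vahidi Ferdowsi. Choquet--Deny groups and the infinite conjugacy class property. \emph{Ann. of Math.} 190 (2019).

\bibitem[Fur98]{Fur} H. Furstenberg. Stiffness of group actions. In \emph{Lie groups and ergodic theory (Mumbai, 1996)}, 105--117, 1998.

\bibitem[GR85]{GR} Y. Guivarc'h, A. Raugi. Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence. \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985).

\bibitem[HdS22]{HdS} W. He, N. de Saxc\'e. Semisimple random walks on the torus. arXiv:2204.11453.

\bibitem[How77]{Howe} R. Howe. On representations of discrete, finitely generated, torsion-free, nilpotent groups. \emph{Pacific J. Math.} 73 (1977), 281--305.

\bibitem[LV22]{LV} A. Levit, I. Vigdorovich. Characters of solvable groups, Hilbert--Schmidt stability and dense periodic measures. arXiv:2206.02268.

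\bibitem[Mar91]{Mar} G. Margulis. \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem[MS16]{MSG} A. Mohammadi, A. Salehi Golsefidy. Characteristic free measure rigidity for the action of solvable groups on homogeneous spaces. arXiv:1612.00537.

\bibitem[Tho64]{Thoma} E. Thoma. \"Uber unit\"are Darstellungen abz\"ahlbarer, diskreter Gruppen. \emph{Math. Ann.} 153 (1964), 111--138.

\end{thebibliography}
\end{document}
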